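\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\s}{\mathfrak S}
\newcommand{\dist}{\mathsf d}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}
\newcommand{\NN}{{}^*\mathbb N}

\begin{document}

\title[A uniform Tits alternative]{A uniform Tits alternative for hierarchically hyperbolic groups and cubulated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

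\begin{abstract}
We prove that every hierarchically hyperbolic group satisfies a uniform Tits alternative: a finite subset either generates a virtually abelian subgroup, or two words of uniformly bounded length in it generate an undistorted nonabelian free group. No assumption on torsion, colorability or acylindricity is needed. In particular, a hierarchically hyperbolic group is virtually abelian or has uniform exponential growth, which answers a question of Abbott, Ng, and Spriano. We prove the same alternative for every group acting with stabilizers of bounded order on a finite-dimensional CAT(0) cube complex. The action need not be cocompact, the complex need not have a factor system, and the length of the words is bounded in terms of the dimension and the order of the stabilizers alone.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group has \emph{uniform exponential growth} if the growth rates
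$\lambda(S)=\lim_n\frac1n\log|S^n|$
of its finite generating sets $S$ have a positive lower bound. Here and below, a subset of a group is called \emph{symmetric} if it is closed under inversion and contains the identity, and generating sets are symmetric.

Exponential growth does not imply uniform exponential growth \cite{Wil}, and Sauer and Schesler have recently found counterexamples that are finitely presented \cite{SS1} or acylindrically hyperbolic \cite{SS2}. In the positive direction, the strongest form of uniformity one usually asks for is a \emph{uniform Tits alternative}, in which bounded words generate a free group as soon as this is not prevented by the structure of the subgroup. Such alternatives hold for linear groups \cite{Bre} and mapping class groups \cite{Man}. This paper establishes one for hierarchically hyperbolic groups (HHGs) and for groups acting on CAT(0) cube complexes.

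\begin{theorem}\label{thm:hhg}
Let $(G,\s)$ be a hierarchically hyperbolic group. There is a constant $M$ such that, for every finite symmetric set $S\subseteq G$, either
\begin{enumerate}[(a)]
\item $\langle S\rangle$ is virtually abelian, or
\item $S^M$ contains two elements that freely generate an undistorted free subgroup of $G$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:cube}
For all $d,B\ge1$ there is a constant $M=M(d,B)$ with the following property. Let $G$ act on a CAT(0) cube complex of dimension at most $d$, with all vertex stabilizers of order at most $B$. Then, for every finite symmetric set $S\subseteq G$, either
\begin{enumerate}[(a)]
\item $\langle S\rangle$ is virtually abelian, or
\item $S^M$ contains two elements that freely generate a free group whose orbit maps are quasi-isometric embeddings.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:cube} is a uniform version of the Tits alternative of Sageev and Wise \cite{SW}. The bound $B$ cannot be replaced by properness, since the lamplighter group acts properly on a product of two trees. Both theorems are proved by a limiting argument, and we do not obtain explicit values of $M$.

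\subsection{Uniform exponential growth}
The theorems give bounds on growth and on F{\o}lner constants that hold for all subgroups at once.

\begin{coro}\label{cor:growth}
Let $G$ and $M$ be as in Theorem~\ref{thm:hhg} or Theorem~\ref{thm:cube}, and let $S\subseteq G$ be a finite symmetric set such that $\langle S\rangle$ is not virtually abelian. Then $\lambda(S)\ge(\log3)/M$, and every finite set $Z\subseteq G$ satisfies $\max_{s\in S}|sZ\smallsetminus Z|\ge|Z|/2M$.
\end{coro}

\begin{coro}\label{cor:ueg}
Suppose that a group has a finite-index subgroup that is hierarchically hyperbolic, or that acts properly and cocompactly on a CAT(0) cube complex. Then the group is virtually abelian or has uniform exponential growth.
\end{coro}

Abbott, Ng, and Spriano proved that a virtually torsion-free HHG has uniform exponential growth or is quasi-isometric to a product $\mathbb Z\times E$ \cite[Theorem~1.2]{ANS}. They asked whether an HHG that is not virtually abelian can fail to have uniform exponential growth \cite[Question~1.6]{ANS}. Wan and Yang \cite{WY} proved uniform exponential growth, with a single bound for all finitely generated subgroups that are not virtually abelian, when the HHG is \emph{colorable}. They asked about the remaining case. There are HHGs that are not virtually torsion-free \cite{Hug} and HHGs that are not colorable \cite{Hag}. Corollary~\ref{cor:growth} answers both questions.

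For cube complexes, uniform exponential growth was proved in dimension two by Kar and Sageev \cite{KS} and by Gupta, Jankiewicz, and Ng \cite{GJN}, who also treat complexes with isolated flats. In higher dimensions, \cite[Theorem~1.1]{ANS}, which uses the appendix to that paper by Gupta and Petyt, covers virtually free cocompact actions on complexes with a factor system. Factor systems need not exist \cite{She}. Theorem~\ref{thm:cube} holds in every dimension and requires neither a factor system nor cocompactness.

\subsection{Free subgroups}
The arguments of \cite{WY,KS,GJN} produce free \emph{semigroups}. Short free \emph{subgroups} of a virtually torsion-free HHG were found in \cite{ANS} when the top-level hyperbolic space is non-elementary, or when the group is hierarchically acylindrical and not quasi-isometric to a product $\mathbb Z\times E$. Zalloum \cite{Zal} found short stable free subgroups in irreducible virtually torsion-free HHGs, and proved an effective Tits alternative for virtually compact special groups. He records the problem of finding effective Tits alternatives in general, attributing it to Hagen, to Abbott--Ng--Spriano, and to Sageev. Theorems~\ref{thm:hhg} and~\ref{thm:cube} solve it for the two classes considered here. They apply, for instance, to all subgroups of the Burger--Mozes groups, whose actions on the tree factors are not acylindrical.

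\subsection{About the proofs}
Without acylindricity, two axes may overlap along a segment much longer than their translation lengths, so that no bounded powers play ping-pong. In addition, torsion may prevent the generators from having axes, and translation lengths on an individual domain of an HHG can be arbitrarily small \cite{AHPZ}. We therefore do not start from the axis of a generator.

Instead, we assume that there is a sequence of counterexamples $S_n$ and consider the group $\Gamma$ of bounded words in an ultraproduct. We do not rescale, so all scales remain visible. The group $\Gamma$ acts on a set of thick halfspaces, called curtains, with no ping-pong configuration. We show that everything skewered by an element of $\Gamma$ lies in one of finitely many \emph{ends}, and that commutators translate slowly along each end. An inequality of Bochi type then shows that large sets of commutators would yield large sets of elements that almost fix a point. Hence a finite-index subgroup of $\Gamma$ has finitely many commutators, and $\langle S_n\rangle$ is virtually abelian for almost every $n$.

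Several ingredients have precedents. Flipping and double skewering are due to Caprace and Sageev \cite{CS}. Curtains were introduced in \cite{PSZ}, and were flipped and skewered in HHGs in \cite{Zal}. The homomorphisms in Section~\ref{sec:case1} are modeled on those in Caprace's appendix to \cite{CFI} and in \cite{Fio}. Counting commutators is an idea used in \cite{WY}, and Bochi-type inequalities for hyperbolic spaces appear in \cite{Ore,BF}.

\medskip
\noindent\textbf{Organization:}
Section~\ref{sec:background} sets up curtain systems and recalls the results we quote. Section~\ref{sec:structure} contains the statements that do not involve a limit. The theorems and corollaries are proved in Section~\ref{sec:proof}.

\section{Background and past results}\label{sec:background}

We write $\Ram(p,q)$ for the Ramsey number. We use Dilworth's theorem in the form that a poset, finite or not, whose antichains have at most $d$ elements is a union of $d$ chains.

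\subsection{Curtain systems}

\begin{defn}
A \emph{curtain system} on a set $X$ is a set $\HH$ with an involution $h\mapsto h^*$, together with a nonempty set $h^+\subseteq X$ for each $h\in\HH$, such that $h^+$ is disjoint from $h^-:=(h^*)^+$. The \emph{middle} of $h$ is $X\smallsetminus(h^+\cup h^-)$, and $h$ \emph{separates $x$ from $y$} if $x\in h^-$ and $y\in h^+$. We write
\[
h<k\quad\text{if}\quad X\smallsetminus h^-\subsetneq k^+,
\qquad\qquad
h\preceq k\quad\text{if}\quad h^+\cap k^-=\emptyset .
\]
Curtains $h,k$ \emph{face} each other if $h<k^*$, and they \emph{cross} if all four sets $h^\pm\cap k^\pm$ are nonempty. The system has \emph{dimension at most $d$} if no $d+1$ curtains pairwise cross.
\end{defn}

The following properties are immediate from the definition.
\begin{enumerate}
\item[(C1)] The relation $<$ is a strict partial order, and $h<k$ implies $h^+\subseteq k^+$ and $h\preceq k$. The involution reverses both $<$ and $\preceq$. Facing is symmetric and passes to smaller curtains, and no curtain faces itself.
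\item[(C2)] If $l<h\preceq k<m$, then $l<m$.
\item[(C3)] If $h$ and $k$ do not cross, then $h\preceq k$, or $k\preceq h$, or $h\preceq k^*$, or $h^*\preceq k$. The third option is impossible if $h^+\cap k^+\ne\emptyset$, for example if $h,k$ have a common lower bound. The fourth is impossible if $h^-\cap k^-\neq\emptyset$, for example if they have a common upper bound.
\end{enumerate}

Chains, bounds, and the symbol $\le$ always refer to the order $<$. The members of a chain have disjoint middles. Let $\ch(x,y)$ be the largest cardinality of a chain of curtains separating $x$ from $y$. We always assume that this is finite. The function $\ch+1$ is symmetric and satisfies the triangle inequality. For $h<k$, let $\gap(h,k)$ be the largest cardinality of a chain strictly between $h$ and $k$. This is also finite.

Let a group act compatibly on $X$ and $\HH$. An element $g$ \emph{skewers} $h$ if $gh<h$. For a finite symmetric subset $T$ of the group, subadditivity shows that
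\[
\ell(T):=\lim_{n\to\infty}\frac1n\max_{g\in T^n}\big(\ch(x,gx)+1\big)
=\inf_{n\ge1}\frac1n\max_{g\in T^n}\big(\ch(x,gx)+1\big)
\]
exists and does not depend on $x\in X$. Note that $\ell(T^k)=k\ell(T)$. For $A\ge1$, we call the action \emph{$A$--centered} if for every such $T$ there is $x\in X$ with $\ch(x,tx)\le A\ell(T)+A$ for all $t\in T$.

\subsection{Finding free groups}
Elements $a,b$ form a \emph{Schottky pair} if there are four pairwise facing curtains $h_a,h_{a^{-1}},h_b,h_{b^{-1}}$ with $a\,h_{a^{-1}}^*<h_a$ and $b\,h_{b^{-1}}^*<h_b$.

\begin{lemma}\label{lem:pingpong}
If $a,b$ is a Schottky pair, then there are four points of $X$ such that every reduced word $w$ of length $n\geq 1$ in $a^{\pm1},b^{\pm1}$ satisfies $\ch(x,wx)\ge n$ for one of these points $x$. In particular, $a$ and $b$ freely generate a free group.
\end{lemma}

\begin{proof}
We have $s\,h_{s^{-1}}^*<h_s$ for all four letters $s$, and hence $s\,h_t<h_s$ whenever $t\ne s^{-1}$. Fix points $x_t\in h_t^+$. Given $w=s_1\cdots s_n$, choose a letter $t\notin\{s_1,s_n^{-1}\}$. Then
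\[
h_{s_1}>s_1h_{s_2}>\dots>s_1\cdots s_{n-1}h_{s_n}>wh_t .
\]
Since $x_t\in h_{s_1}^-$, the first $n$ of these curtains separate $x_t$ from $wx_t$.
\end{proof}

\subsection{Injective spaces and cube complexes}
Let $Y$ be an injective metric space, and let $P(Y)$ be the set of functions $f\colon Y\to\mathbb R$ with $f(z)+f(z')\ge\dist(z,z')$ for all $z,z'$. There is a map $p\colon P(Y)\to Y$ that is $1$--Lipschitz for the supremum distance and equivariant under isometries of $Y$ \cite[Propositions~3.1 and~3.7]{Lang}. For a single isometry, the next lemma is contained in \cite[Section~2]{AHPZ}.

\begin{lemma}\label{lem:injective}
Let $T$ be a finite symmetric set of isometries of an injective space $Y$, let $y\in Y$, and let $\mu>\lim_n\frac1n\max_{g\in T^n}\dist(y,gy)$. Then some point of $Y$ is moved a distance at most $\mu$ by every element of $T$.
\end{lemma}

\begin{proof}
The function $f(z)=\sup_{g\in\langle T\rangle}\big(\dist(z,gy)-\mu|g|_T\big)$ is finite by the choice of $\mu$. It lies in $P(Y)$ because $f(z)\ge\dist(z,y)$. For $t\in T$ we have $\|f\circ t^{-1}-f\|_\infty\le\mu$, so $p(f)$ is the required point.
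\end{proof}

Let $Y$ be a CAT(0) cube complex of dimension at most $d$. Its halfspaces form a curtain system of dimension at most $d$ on the vertex set. Here $<$ is proper inclusion and $\preceq$ is inclusion. By Dilworth's theorem, the $\ell^1$ metric satisfies $\ch\le\dist_1\le d\cdot\ch$ on vertices. The $\ell^\infty$ metric on $Y$ is injective \cite{Bow} and satisfies $\dist_\infty\le\dist_1\le d\cdot\dist_\infty$.

\begin{lemma}\label{lem:cubecenter}
Every action on $Y$ is $(d^2+2d)$--centered. If $T$ is a finite symmetric set of automorphisms with $d^2\ell(T)<\frac1{2d+2}$, then $T$ stabilizes a cube.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:injective}, for every $\mu>d^2\ell(T)$ there is $y\in Y$ with $\dist_1(y,ty)\le\mu$ for all $t\in T$. Since $y$ is within $d/2$ of a vertex, the first claim follows.

For the second, take $\mu<\frac1{2d+2}$. Each hyperplane $H$ gives a $1$--Lipschitz coordinate $\varphi_H\colon Y\to[-\frac12,\frac12]$, defined up to sign, and $|\varphi_H(y)|<\frac12$ for at most $d$ hyperplanes. So some open interval $J\subseteq(0,\frac12)$ of length $\frac1{2d+2}$ contains none of the numbers $|\varphi_H(y)|$. Rounding to $\pm\frac12$ the coordinates whose absolute value lies above $J$ determines a face $\sigma$ of the smallest cube containing $y$. For $t\in T$, the numbers $|\varphi_H(ty)|$ also avoid $J$, and each coordinate of $ty$ is within $\mu$ of the corresponding coordinate of $y$. Thus the same rule applied to $ty$ gives the same cube, that is, $t\sigma=\sigma$.
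\end{proof}

\subsection{Hierarchically hyperbolic groups}\label{sec:hhgdef}
We refer to \cite{BHS} for the definition, and list the properties that we use. An HHG $(G,\s)$ has a word metric $\dist_G$ and a set $\s$ of \emph{domains}. Two distinct domains are properly nested ($\pnest$), orthogonal ($\perp$), or transverse ($\trans$), and there is a unique $\nest$--maximal domain. Each $U\in\s$ has a geodesic hyperbolic space $\CC U$ and a projection $\pi_U\colon G\to\CC U$. There is a point $\rho^V_W\in\CC W$ whenever $V\pnest W$ or $V\trans W$. We suppress $\pi_U$ when writing distances $\dist_U$ in $\CC U$.

The group $G$ acts on $\s$ preserving the relations, and it acts on $\bigsqcup_U\CC U$ by isometries $\CC U\to\CC(gU)$. Since $G$ acts freely on itself, we may take the projections to be single-valued with $g\pi_U(x)=\pi_{gU}(gx)$. We normalize the structure as in \cite[Proposition~1.16]{DHS}. There are then constants $E,N\ge1$ such that the following hold.
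\begin{enumerate}
\item[(H1)] Each $\CC U$ is $E$--hyperbolic. Each $\pi_U$ is $(E,E)$--coarsely Lipschitz and has $E$--dense image. Moreover, $\dist_{gW}(g\rho^V_W,\rho^{gV}_{gW})\le E$.
\item[(H2)] A set of pairwise nested, or of pairwise orthogonal, domains has at most $N$ elements.
\item[(H3)] (Consistency.) If $U\trans V$, then $\min\{\dist_U(x,\rho^V_U),\dist_V(x,\rho^U_V)\}\le E$ for all $x\in G$.
\item[(H4)] (Bounded geodesic image.) If $V\pnest W$ and $\dist_V(x,y)>E$, then every geodesic from $\pi_W(x)$ to $\pi_W(y)$ passes within $E$ of $\rho^V_W$.
\item[(H5)] (Partial realization.) Given pairwise orthogonal domains $U_i$ and points $p_i\in\CC U_i$, there is $x\in G$ with $\dist_{U_i}(x,p_i)\le E$ for all $i$, and with $\dist_V(x,\rho^{U_i}_V)\le E$ whenever $U_i\pnest V$ or $U_i\trans V$.
\item[(H6)] (Large links.) Given $W\in\s$ and $x,y\in G$, there is a set of at most $E\dist_W(x,y)+E$ domains properly nested in $W$ such that every $V\pnest W$ with $\dist_V(x,y)>E$ is nested in one of them.
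\item[(H7)] (Distance formula.) For all large $s$, the distance $\dist_G(x,y)$ is comparable, up to multiplicative and additive constants depending on $s$, to the sum of those $\dist_U(x,y)$ that are at least $s$.
\end{enumerate}
The \emph{level} of $U$ is the largest cardinality of a $\nest$--chain with greatest element $U$. It lies between $1$ and $N$. We need one further result.

\begin{theorem}[Haettel--Hoda--Petyt \cite{HHP}]\label{thm:hhp}
Every hierarchically hyperbolic group acts properly and coboundedly by isometries on an injective metric space. In particular, the orbit maps are quasi-isometries.
\end{theorem}

\section{Structural results}\label{sec:structure}

\subsection{Flipping}
The first lemma is an order-theoretic version of the flipping and double skewering lemmas of \cite{CS}.

\begin{lemma}\label{lem:flip}
Let $\Gamma$ act on a curtain system $\HH$, and suppose that $\Gamma$ contains no Schottky pair. Then there is a $\Gamma$--invariant, upward closed set $\Omega\subseteq\HH$ that contains $h$ or $h^*$ for every $h\in\HH$, and that contains no three pairwise facing curtains.
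\end{lemma}

\begin{proof}
By Zorn's lemma there is a maximal $\Gamma$--invariant set $\xi\subseteq\HH$ containing no facing pair. If $k\in\xi$ and $k<h$, then $\xi\cup\Gamma h$ contains no facing pair, by (C1). So $\xi$ is upward closed. Put $\mathcal U=\{h: h,h^*\notin\xi\}$ and $\Omega=\xi\cup\mathcal U$. Then $\Omega$ is invariant and contains $h$ or $h^*$ for every $h$. It is upward closed: if $h\in\mathcal U$ and $h<k\notin\Omega$, then $k^*\in\xi$ and $k^*<h^*$, which is impossible.

No $h\in\mathcal U$ faces an element $k\in\xi$, since $k<h^*$ would give $h^*\in\xi$. This has two consequences. First, any three pairwise facing elements of $\Omega$ lie in $\mathcal U$. Second, by maximality of $\xi$, each element of $\mathcal U$ faces one of its own translates. Applying this to $h^*$, we see that for each $h\in\mathcal U$ there is $u_h\in\Gamma$ with $u_hh^*<h$. If $h,k\in\mathcal U$ face each other, then
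\begin{equation}\label{eq:skewer}
u_ku_hh^*<u_kh<u_kk^*<k.
\end{equation}

Suppose that $h_1,h_2,h_3\in\mathcal U$ are pairwise facing, and let $u=u_{h_3}$. For $i,j\in\{1,2\}$ we have $uh_i<uh_3^*<h_3<h_j^*$. So $h_1,h_2,uh_1,uh_2$ are pairwise facing. Applying \eqref{eq:skewer} to the first two and to the last two gives a Schottky pair, a contradiction.
\end{proof}

\subsection{A Bochi-type inequality}
The next result detects $\ell(T)$ by a single bounded word. It is important that the lower bound on the gap does not depend on the size of $T$.

\begin{prop}\label{prop:bochi}
For all $d,A,q\geq 1$ there is $n$ with the following property. Consider an $A$--centered action on a curtain system of dimension at most $d$, and a symmetric set $T$ with $|T|\le q$ and $\ell(T)\ge16(d+2)$. Then there are $1\le j\le n$, an element $w\in T^j$, and a curtain $u$ such that
\[
wu<u\qquad\text{and}\qquad\gap(wu,u)\ge j\,\ell(T)/4 .
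\]
\end{prop}

\begin{proof}
Write $\ell=\ell(T)$ and $D=2A$, and choose $x$ with $\ch(x,tx)\le D\ell$ for all $t\in T$. The integer $n$ is specified below. There is a word $t_1\cdots t_n$ in $T$ such that, writing $p_i=t_1\cdots t_i$ and $p_0=1$, some chain of at least $n\ell-1$ curtains separates $x$ from $p_nx$.

Discard the members of the chain whose middle contains one of $p_1x,\dots,p_{n-1}x$. At least $n\ell-n\ge\frac34n\ell$ remain. Let $\mathcal B_i$ consist of the remaining curtains $h$ for which $i$ is the least index with $p_ix\in h^+$. They separate $p_{i-1}x$ from $p_ix$, so $a_i:=|\mathcal B_i|\le D\ell$. If $i<i'$, then every member of $\mathcal B_i$ is greater than every member of $\mathcal B_{i'}$.

Call $i\le n$ \emph{good} if
\begin{equation}\label{eq:good}
a_i+\dots+a_{i'-1}\ge(i'-i)\ell/2\qquad\text{for all }i<i'\le n+1.
\end{equation}
There are at least $n/4D$ good indices, by the following argument of Pliss. Let $\sigma_i=\sum_{k=i}^n(a_k-\ell/2)$ and $\mu_i=\max\{\sigma_i,\dots,\sigma_{n+1}\}$. Then $\mu_{n+1}=0$ and $\mu_1\ge n\ell/4$. Moreover, $\mu_i=\mu_{i+1}$ if $i$ is not good, and $\mu_i\le\mu_{i+1}+D\ell$ for every $i$.

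For good $i$, write $p_{i-1}^{-1}\mathcal B_i=\{u_i^1>u_i^2>\cdots\}$. This is a chain of at least $\ell/2$ curtains separating $x$ from $t_ix$. Let $f_i(P)$ be the largest cardinality of a chain separating $x$ from $t_ix$ whose least element is $u_i^P$. Then $f_i(P)+1\le f_i(P+1)\le D\ell$. Put
\[
s=\Big\lfloor\frac{\ell}{4(d+2)}\Big\rfloor\ge4,\qquad P_r=(d+1-r)s\quad(0\le r\le d),
\]
so that $P_r+1\le\ell/4$. The \emph{type} of $i$ consists of $t_i$ and the integers $\lfloor2f_i(P_r+1)/s\rfloor$ for $0\le r\le d$. Since $\ell/s\le8(d+2)$, there are at most $q(16D(d+2)+1)^{d+1}$ types. We choose $n$, depending only on $d,A,q$, so large that there are good indices $i_0<\dots<i_d$ of the same type.

The $d+1$ curtains $u_{i_r}^{P_r}$ separate the same pair of points. By (C3), two of them are related by $\preceq$. Call these $u_i^P$ and $u_{i'}^{P'}$, where $i<i'$, so that $P'\le P-s$. If $u_{i'}^{P'}\preceq u_i^P$, then $u_{i'}^{P'+1}<u_i^{P-1}$ by (C2), and so
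\[
f_{i'}(P'+1)>f_i(P-1)\ge f_i(P'+1)+s-2\ge f_i(P'+1)+s/2 .
\]
This is impossible because $i$ and $i'$ have the same type. Hence $u_i^P\preceq u_{i'}^{P'}$, and $u:=u_i^{P+1}$ satisfies $u<u_{i'}^{P'-1}$.

Now $p_{i-1}u$ is the $(P+1)$st member of $\mathcal B_i$, while $p_{i'-1}u$ is less than a member of $\mathcal B_{i'}$. So all but $P+1$ members of $\mathcal B_i\cup\dots\cup\mathcal B_{i'-1}$ lie strictly between these two curtains. By \eqref{eq:good}, this is a chain of at least $(i'-i)\ell/4$ curtains. Translating by $p_{i-1}^{-1}$ gives the result with $w=t_i\cdots t_{i'-1}$ and $j=i'-i$.
\end{proof}

\subsection{Curtains in a hierarchically hyperbolic group}
Let $(G,\s)$ be an HHG. For a geodesic $\alpha\colon[0,L]\to\CC U$, define
\[
f_\alpha(z)=\tfrac12\big(\dist_U(z,\alpha(0))-\dist_U(z,\alpha(L))+L\big)\in[0,L].
\]
This function is $1$--Lipschitz and $f_\alpha(\alpha(t))=t$. On a geodesic containing $\alpha$, it equals $0$ before $\alpha$ and $L$ after $\alpha$. By tree approximation there is a constant $c\ge E$, depending only on $E$, such that the following hold.
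\begin{enumerate}
\item[(T1)] On a geodesic $[z,z']$, the function $f_\alpha$ stays within $c$ of the interval between $f_\alpha(z)$ and $f_\alpha(z')$.
\item[(T2)] If $f_\alpha(z)\le t-c$ and $f_\alpha(z')\ge t+c$, then every geodesic $[z,z']$ passes within $c$ of $\alpha(t)$.
\item[(T3)] If $\alpha$ precedes $\alpha'$ along a geodesic and their interiors are disjoint, then $f_{\alpha'}(z)>c$ implies $f_\alpha(z)\ge L-c$.
\item[(T4)] Geodesics whose respective endpoints are within $E$ are at Hausdorff distance at most $c$.
\end{enumerate}

Fix $R=100cN$. A \emph{$U$--curtain} $h$ is a geodesic $\alpha\colon[0,3R]\to\CC U$, and $h^*$ is the reversed geodesic. We write $f_h=f_\alpha$, also for its composition with $\pi_U$, and put
\[
h^-=\{x\in G: f_h(x)\le R\},\qquad h^+=\{x\in G: f_h(x)\ge2R\}.
\]
These sets are nonempty by (H1), and their projections to $\CC U$ are at least $R$ apart. Letting $U$ vary, we obtain a $G$--invariant curtain system on $G$. The \emph{level} of a curtain is that of its domain.

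The \emph{center} of $h$ is $o(h)=\alpha(3R/2)$. Points of $G$ that project within $E$ of $o(h)$ lie in the middle of $h$. For $U\nest W$, put $o_W(h)=o(h)$ if $U=W$, and $o_W(h)=\rho^U_W$ otherwise. By (T2) or (H4):
\begin{equation}\label{eq:pass}
\text{if $h$ separates $x$ from $y$, then every geodesic $[\pi_W(x),\pi_W(y)]$ passes within $c$ of $o_W(h)$.}
\end{equation}

Suppose that $h$ and $k$ are subsegments of a geodesic $[\pi_U(x),\pi_U(y)]$ with disjoint interiors, and that $h$ precedes $k$. Both separate $x$ from $y$, and $k<h$. Indeed, (T3) gives $G\smallsetminus k^-\subseteq h^+$, and a point projecting within $E$ of the terminal point of $h$ lies in $k^-\cap h^+$.

\begin{lemma}\label{lem:hhgcurtains}
Two curtains cross if and only if their domains are orthogonal, so the system has dimension at most $N$. There is $A$ such that $\ch\le\dist_G\le A\ch+A$ and the action of $G$ is $A$--centered.
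\end{lemma}

\begin{proof}
Let $h$ be a $V$--curtain and $k$ a $W$--curtain. If $V\perp W$, they cross by (H5). If $V\trans W$, then one of $h^\pm$ projects more than $E$ away from $\rho^W_V$, and one of $k^\pm$ projects more than $E$ away from $\rho^V_W$. These two sets are disjoint by (H3). Finally, suppose that $V\nest W$ and that $h,k$ cross. Applying \eqref{eq:pass} and (T1) to points of $h^-\cap k^+$ and $h^+\cap k^+$ gives $f_k(o_W(h))\ge2R-2c$. Using $k^-$ instead gives $f_k(o_W(h))\le R+2c$, a contradiction.

Since $R>2E$, an edge path from $x$ to $y$ meets the middle of each curtain separating $x$ from $y$. Hence $\ch\le\dist_G$.

For the other inequality, fix a threshold $s\ge3R$ for (H7). For each $U$ with $\dist_U(x,y)\ge s$, cut at least $\dist_U(x,y)/6R$ consecutive curtains from a geodesic $[\pi_U(x),\pi_U(y)]$. Two of these curtains with the same domain are comparable. We claim that this also holds for a $U$--curtain $h$ and a $V$--curtain $k$ in the collection when $U\trans V$.

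By (H3) we may assume that $\dist_V(x,\rho^U_V)\le E$. Then $\dist_V(y,\rho^U_V)>E$, so $\dist_U(y,\rho^V_U)\le E$. Thus $f_k(\rho^U_V)\le E$ and $f_h(\rho^V_U)\ge3R-E$. If $z\notin k^-$, then $\dist_V(z,\rho^U_V)>E$, so $\dist_U(z,\rho^V_U)\le E$ and $z\in h^+$. A point $z$ with $|f_h(z)-5R/2|\le E$ lies in $h^+$ and has $\dist_U(z,\rho^V_U)>E$, so it also lies in $k^-$. Hence $k<h$, proving the claim.

By (H2), an antichain in the collection therefore has fewer than $\Ram(N+1,N+1)$ elements. Dilworth's theorem and (H7) now bound $\dist_G$ by an affine function of $\ch$. It follows that the orbit map of Theorem~\ref{thm:hhp} is a quasi-isometry with respect to $\ch$. By Lemma~\ref{lem:injective}, the action is $A$--centered for some $A$.
\end{proof}

When $W$ is fixed and the domains of $h,k$ are nested in $W$, we write $|h,k|=\dist_W(o_W(h),o_W(k))$.

\begin{lemma}\label{lem:sandwich}
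Let $l<m<k$, where $l$ and $k$ are $W$--curtains. Then the domain of $m$ is nested in $W$, and $o_W(m)$ lies within $2c$ of every geodesic $[o(l),o(k)]$. In particular,
\[
|l,k|\le|l,m|+|m,k|\le|l,k|+4c .
\]
If $k_0<\dots<k_r$ are $W$--curtains, then $|k_0,k_r|\ge r$.
\end{lemma}

\begin{proof}
Let $V$ be the domain of $m$. Let $x,y\in G$ project within $E$ of $o(k)$ and $o(l)$, respectively. They lie in the middles of $k$ and $l$, so $m$ separates $x$ from $y$, and $\dist_V(x,y)\ge R$. If $V$ were not nested in $W$, then (H5) would allow us to choose $x,y$ with $\dist_V(x,y)\le2E$. So $V\nest W$, and the location of $o_W(m)$ follows from \eqref{eq:pass} and (T4).

If $l<k$ are $W$--curtains and $y$ is as above, then $y\in k^+$. So $f_k(o(l))\ge2R-E$ and $|l,k|\ge R/2-E\ge4c+1$. The last statement follows by induction on $r$.
\end{proof}

The first conclusion of the next lemma is a form of Durham's strong passing-up property \cite{Dur}. We include a proof.

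\begin{lemma}\label{lem:passup}
For each $K\ge20R$ there is $P=P(K)$ with the following property. Suppose that $l<m_i<h$ for $1\le i\le P$, where the curtains $m_i$ have pairwise distinct domains $V_i$. Then there are $i,j$ and a domain $W$ such that $V_i,V_j\pnest W$ and $\dist_W(\rho^{V_i}_W,\rho^{V_j}_W)\ge K$. Moreover, there is a $W$--curtain $k$ with $l<k<h$.
\end{lemma}

\begin{proof}
Suppose that no such $i,j,W$ exist. We show by induction on $\nu$ that there is $P_\nu$, depending only on $\nu$, $K$ and $E$, with the following property. For every $W$ of level at most $\nu$ and all $x,y\in G$, at most $P_\nu$ of the $V_i$ satisfy $V_i\nest W$ and $\dist_{V_i}(x,y)>2\nu E$.

We can take $P_1=1$. Let $\nu\ge2$, and consider those $V_i\pnest W$ with $\dist_{V_i}(x,y)>2\nu E$. By (H4), the points $\rho^{V_i}_W$ lie within $E$ of a geodesic $\sigma=[\pi_W(x),\pi_W(y)]$. They are pairwise less than $K$ apart, so they lie within $E$ of a subsegment of length at most $K+2E$. Extend this subsegment by $10c$ in each direction, as far as $\sigma$ allows, to obtain $[p,q]\subseteq\sigma$.

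If $p=\pi_W(x)$, put $x'=x$. Otherwise choose $x'$ with $\dist_W(x',p)\le E$. In that case (T4) shows that a geodesic $[\pi_W(x),\pi_W(x')]$ stays more than $E$ away from each $\rho^{V_i}_W$, so $\dist_{V_i}(x,x')\le E$ by (H4). Define $y'$ similarly. Then $\dist_W(x',y')\le K+24c$ and $\dist_{V_i}(x',y')>2(\nu-1)E$. By (H6) and induction, we can take $P_\nu=1+(E(K+24c)+E)P_{\nu-1}$.

Now fix $x\in h^-$ and $y\in l^+$. Every $m_i$ separates $x$ from $y$, so $\dist_{V_i}(x,y)\ge R>2NE$. Applying the above to the maximal domain gives a contradiction if $P>P_N$. This proves the first statement.

The points $\rho^{V_i}_W$ and $\rho^{V_j}_W$ lie within $E$ of two points of a geodesic $[\pi_W(x),\pi_W(y)]$, say in this order. Between these two points, cut three consecutive curtains $k_1>k_2>k_3$ from the geodesic. Then $f_{k_1}(\rho^{V_i}_W)\le E$. If $z\in k_1^+$, then $f_{k_1}\ge2R-c$ on a geodesic $[\pi_W(z),\pi_W(y)]$, by (T1). So $\dist_{V_i}(z,y)\le E$ by (H4), and $z\notin m_i^-$. Thus $k_1\preceq m_i$. Symmetrically, $m_j\preceq k_3$. Now (C2) gives $l<k_2<h$.
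\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We prove Theorems~\ref{thm:hhg} and~\ref{thm:cube} together. By Lemma~\ref{lem:pingpong} and the comparison of $\ch$ with $\dist_G$ or $\dist_1$, it is enough to find $M$ such that $S^M$ contains a Schottky pair whenever $\langle S\rangle$ is not virtually abelian.

Suppose that there is no such $M$. Then for each $n$ there are a group $G_n$ acting on a curtain system $\HH_n$ and a finite symmetric set $S_n\subseteq G_n$, such that $\langle S_n\rangle$ is not virtually abelian and $S_n^{\,n}$ contains no Schottky pair. We are in one of two cases.
\begin{description}
\item[Case 1] Each $\HH_n$ is the set of halfspaces of a CAT(0) cube complex of dimension at most $d$, with vertex stabilizers of order at most $B$.
\item[Case 2] Each $G_n$ is the fixed HHG $G$, with the curtain system of Lemma~\ref{lem:hhgcurtains}. We put $d=N$.
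\end{description}
In both cases the systems have dimension at most $d$, and the actions are $A$--centered for a fixed $A$.

Fix a nonprincipal ultrafilter on $\mathbb N$ and take ultraproducts of all these objects. We obtain a group $\mathbf G$ acting on a set $\mathbf X$ with curtains $\HH$. By {\L}o\'s's theorem, the relations $<$ and $\preceq$ and the crossing relation can be computed coordinatewise, (C1)--(C3) hold, and no $d+1$ curtains pairwise cross. The functions $\ch$, $\gap$, $\ell$ and the distances now take values in the ultrapowers $\NN$ and ${}^*\mathbb R$. In Case~2, domains and their hyperbolic spaces also mean those of the ultrapower.

The lemmas that we have proved for curtains in cube complexes and HHGs pass to the ultraproduct with the same constants, as does Proposition~\ref{prop:bochi}. The words \emph{finite} and \emph{constant} keep their ordinary meaning. A set is \emph{internal} if it is an ultraproduct of sets. Every nonempty bounded internal subset of $\NN$ has a maximum, and $g^n\in\mathbf G$ is defined for all $g\in\mathbf G$ and $n\in\NN$.

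Let $\mathbf S\subseteq\mathbf G$ be the ultraproduct of the $S_n$, and let
\[
\Gamma=\bigcup_{k\in\mathbb N}\mathbf S^k\le\mathbf G .
\]
By {\L}o\'s's theorem, $\Gamma$ contains no Schottky pair. Lemma~\ref{lem:flip}, whose proof uses only the order and the involution, provides a set $\Omega\subseteq\HH$.

\subsection{Ends}
A \emph{filter} is a nonempty upward closed set $F\subseteq\HH$ in which any two elements, not necessarily distinct, have a common strict lower bound. A property holds for \emph{all sufficiently small} elements of $F$ if it holds for all elements of $F$ below some fixed one. A subset of $F$ is \emph{coinitial} if it has an element below each element of $F$. If a finite union of subsets is coinitial, then so is one of them.

\begin{prop}\label{prop:ends}
There are finitely many filters $F_1,\dots,F_e$, permuted by $\Gamma$, such that whenever an element of $\Gamma$ skewers a curtain $h$, one of $h,h^*$ lies in some $F_i$.
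\end{prop}

\begin{proof}
If $\gamma\in\Gamma$ skewers $h\in\Omega$, we call $\{\gamma^nh:n\in\NN\}\cap\Omega$ the \emph{thread} of $(\gamma,h)$. It is a chain containing $h$, and it has no least element because $\gamma\Omega=\Omega$. So its upward closure is a filter contained in $\Omega$. An \emph{end} is a filter that contains a thread and is maximal among filters contained in $\Omega$. The group $\Gamma$ permutes the ends, and by Zorn's lemma every thread lies in an end. If $\gamma$ skewers $h$, then $\gamma^{-1}$ skewers $h^*$, and one of $h,h^*$ lies in $\Omega$. It therefore suffices to show that there are finitely many ends.

Let $r=\Ram(d+1,3)\ge3$. Call two ends $F,F'$ \emph{opposite} if $k^*<k'$ for all $k\in F$ and $k'\in F'$. By Ramsey's theorem, it is enough to rule out the following two configurations.

\smallskip
\emph{Distinct ends $F_1,\dots,F_r$, no two of which are opposite.}
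Let $i\ne j$. By maximality there is $k\in F_i\smallsetminus F_j$. If $k_i<k$, then no $k_j\in F_j$ satisfies $k_j\preceq k_i$. Otherwise (C2) would put $k$ above an element of $F_j$. Next, there are $k\in F_i$ and $k'\in F_j$ with $k^*\not<k'$. If $k_i<k$ and $k_j<k'$, then $k_i^*\not\preceq k_j$, again by (C2).

So we can choose $k_i\in F_i$ small enough that, by (C3), for all $i\ne j$ either $k_i$ crosses $k_j$ or $k_i\preceq k_j^*$. By the choice of $r$, the second option holds for all pairs among some three indices. For these indices, choose $k_i'<k_i$ in $F_i$. By (C2), these are three pairwise facing elements of $\Omega$, a contradiction.

\smallskip
\emph{Pairwise opposite ends $F_1,\dots,F_r$.}
Let $F_i$ contain the thread of $(\gamma_i,h_i)$. The set of $n\in\NN$ such that $h_j^*<\gamma_i^nh_i$ for all $j\ne i$ is internal and contains $0$. It is bounded in terms of $\gap(h_j^*,h_i)$. Let $n_i$ be its maximum, and put $l_i=\gamma_i^{n_i}h_i$.

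Since $F_i$ is opposite to the other ends, the maximality of $n_i$ gives $\gamma_il_i\notin F_i$. As $F_i$ contains the thread, this means that $\gamma_il_i\notin\Omega$. By invariance, $\gamma_i^{-1}l_i\notin\Omega$. Hence
\[
l_i':=(\gamma_i^{-1}l_i)^*\in\Omega\qquad\text{and}\qquad l_i'<l_i^* .
\]
Choose points $y_i\in h_i^-$. Then $y_i\in l_i^-$, and $y_i\in l_j^+$ for $j\ne i$. For distinct $i,j,k$, the points $y_i,y_j,y_k$ show that $l_i^-\cap l_j^+$, $l_i^+\cap l_j^-$ and $l_i^+\cap l_j^+$ are nonempty. So either $l_i$ crosses $l_j$, or $l_i^*\preceq l_j$. In the second case, $l_i'$ faces $l_j'$ by (C2). By the choice of $r$, we obtain $d+1$ pairwise crossing curtains or three pairwise facing elements of $\Omega$. Both are impossible.
\end{proof}

Let $\Delta\le\Gamma$ be the finite-index subgroup that preserves each $F_i$. A \emph{commutator} will mean an element $[g,g']$ with $g,g'\in\Delta$. We now bound how far commutators can translate along a $\Delta$--invariant filter.

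\subsection{Case 1: cube complexes}\label{sec:case1}

\begin{prop}\label{prop:case1}
In Case~1, no element of $[\Delta,\Delta]$ skewers a member of a $\Delta$--invariant filter $F$.
\end{prop}

\begin{proof}
Call $h\in F$ \emph{tame} if for every $k\in F$ there is $l\in F$ such that each $m\in F$ with $m\le h$ satisfies $m\le k$ or $m\ge l$. Tameness is $\Delta$--invariant.

We claim that all sufficiently small elements of $F$ are tame. Fix $h_0\in F$. By (C3), any two incomparable elements of $\{m\in F:m\le h_0\}$ cross, so this set is a union of $d$ chains. If $h$ is sufficiently small, then each $m\le h$ in $F$ lies in one of those chains that are coinitial in $F$. Given $k\in F$, choose an element below $k$ in each coinitial chain, and let $l\in F$ be a lower bound for these elements. This $l$ has the required property.

Let $\#(l,h)\in\NN$ be the number of halfspaces $m$ with $l\le m\le h$. If $h$ and $k$ are tame and $l\in F$ is sufficiently small, then
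\[
\{m\in\HH: l\le m\le h,\ m\not\le k\}=\{m\in F: m\le h,\ m\not\le k\},
\]
and the same holds with $h$ and $k$ exchanged. So $\#(l,h)-\#(l,k)$ takes a single value $b(h,k)\in{}^*\mathbb Z$ for all sufficiently small $l\in F$. The function $b$ is $\Delta$--invariant, satisfies $b(h,k)+b(k,m)=b(h,m)$, and is positive when $k<h$. It follows that $\chi(\gamma)=b(h,\gamma h)$ is independent of the tame element $h$ and defines a homomorphism $\chi\colon\Delta\to{}^*\mathbb Z$.

Suppose that $\gamma\in\ker\chi$ skewers $v\in F$. Choose a tame $h$ so small that $h,\gamma h,\dots,\gamma^dh$ are all less than $v$. Two of these $d+1$ halfspaces are comparable, and they must be equal because $\chi(\gamma)=0$. So $\gamma^jh=h$ for some $j\ge1$. Then $\#(h,v)=\#(h,\gamma^jv)$, which contradicts $h<\gamma^jv<v$.
\end{proof}

\subsection{Case 2: hierarchically hyperbolic groups}
Here we obtain a quasimorphism instead of a homomorphism. It measures progress in one domain only, and the domains nested in that one are handled by a pigeonhole argument.

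\begin{prop}\label{prop:case2}
In Case~2, there are constants $P_0$ and $C$ such that the following holds for every $\Delta$--invariant filter $F$. Any finite set $T$ of commutators can be partitioned into at most $P_0$ classes so that, if $T'$ is a class and $\gamma\in(T'^{-1}T')^j$ skewers $v\in F$, then $\gap(\gamma v,v)\le Cj$.
\end{prop}

\begin{proof}
\emph{Step 1: the domain of $F$.}
Let $\nu$ be the largest level such that the members of $F$ of level $\nu$ are coinitial. Choose $h_0\in F$ so that no member of $F$ below $h_0$ has greater level. Finitely many members of $F$ always have a lower bound in $F$. So by Lemma~\ref{lem:passup}, only finitely many domains of level $\nu$ carry a member of $F$ below $h_0$. Hence there is a domain $W$ such that the $W$--curtains are coinitial in $F$.

By Lemma~\ref{lem:sandwich}, all sufficiently small members of $F$ have domain nested in $W$. Two domains with the defining property of $W$ are therefore nested in each other. So $W$ is unique, and $\Delta$ fixes $W$. The notation $|m,m'|$ below refers to $W$.

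\smallskip
\emph{Step 2: there is a constant $C_1$ such that each commutator $t$ satisfies $|m,tm|\le C_1$ for all sufficiently small $m\in F$.}
We write $O(1)$ for a quantity bounded by a constant depending only on $E$. Let $k,k'\in F$ be $W$--curtains. By Lemma~\ref{lem:sandwich}, the difference $|l,k|-|l,k'|$ is independent, up to $O(1)$, of the $W$--curtain $l\in F$ below $k$ and $k'$. Let $b(k,k')$ be one of its values. Up to $O(1)$, the function $b$ is $\Delta$--invariant and satisfies $b(k,k')+b(k',k'')=b(k,k'')$. Fix $k$ and put $\beta(g)=b(k,gk)$. Then $\beta(gg')=\beta(g)+\beta(g')+O(1)$ for $g,g'\in\Delta$, and so $\beta(t)=O(1)$.

Let $m\in F$ be less than $k$ and $t^{-1}k$, and let $l\in F$ be a $W$--curtain below $m$ and $tm$. By Lemma~\ref{lem:sandwich} and (H1),
\begin{align*}
|l,tm|&=|l,tk|-|tm,tk|+O(1)\\
&=|l,k|-|m,k|+O(1)=|l,m|+O(1).
\end{align*}
Both $o_W(m)$ and $o_W(tm)$ lie within $2c$ of a geodesic $[o(l),o(k)]$. Hence $|m,tm|=O(1)$.

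\smallskip
\emph{Step 3: if $\gamma\in\Delta$ skewers $v\in F$, then $\{\gamma^nv:n\in\NN\}\cap F$ is coinitial in $F$.}
Let $l_0<l_1<l_2<v$ be $W$--curtains in $F$, where $l_2$ is as small as we wish. Since $v$ does not cross $l_2$, its domain is not orthogonal to $W$. Since $\gamma$ fixes $W$, the same holds for $\gamma^nv$ for all $n\in\NN$. So no $\gamma^nv$ crosses $l_1$, by Lemma~\ref{lem:hhgcurtains}.

Let $n\in\NN$ be maximal with $l_0<\gamma^nv$. Then $\gamma^nv\in F$, so $u=\gamma^{n+2}v$ and $\gamma u$ also lie in $F$. By (C3), either $l_1\preceq u$ or $u\preceq l_1$. The first option gives $l_0<\gamma^{n+1}v$ by (C2), contrary to maximality. The second gives $\gamma u<l_2$, as required.

\smallskip
\emph{Step 4: the partition.}
Put $C=2C_1$, $K=\max\{20R,2C_1+1\}$, and $P_0=P(K)$, where $P$ is as in Lemma~\ref{lem:passup}.

Suppose first that all sufficiently small members of $F$ are $W$--curtains. We use the trivial partition. An element $\gamma\in(T^{-1}T)^j$ is a product of $2j$ commutators. By Step~2, it satisfies $|m,\gamma m|\le Cj$ for all sufficiently small $m\in F$. If $\gamma$ skewers $v\in F$, then by Step~3 we can take $m=\gamma^nv$, so small that $m$, $\gamma m$ and all curtains between them are $W$--curtains. By Lemma~\ref{lem:sandwich},
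\[
\gap(\gamma v,v)=\gap(\gamma m,m)\le|\gamma m,m|\le Cj .
\]

Otherwise, let $\mu$ be the largest level such that the members of $F$ of level $\mu$ that are not $W$--curtains are coinitial. Choose $h_1\in F$ such that every member of $F$ below $h_1$ is a $W$--curtain or has level at most $\mu$. Choose $m\in F$ whose domain $V\pnest W$ has level $\mu$, so small that $tm<h_1$ and $|m,tm|\le C_1$ for all $t\in T$.

We claim that the set $\{tV:t\in T\}$ has fewer than $P_0$ elements. If not, Lemma~\ref{lem:passup} gives a domain $W'$ of level greater than $\mu$ that carries a member of $F$ below $h_1$, together with $t,t'\in T$ such that $\dist_{W'}(\rho^{tV}_{W'},\rho^{t'V}_{W'})\ge K$. The choice of $h_1$ forces $W'=W$. Then $K\le|tm,t'm|\le2C_1$, a contradiction.

Partition $T$ according to the value of $tV$. If $T'$ is a class, then every $\gamma\in\langle T'^{-1}T'\rangle$ fixes $V$. We show that such a $\gamma$ skewers no $v\in F$. Suppose it does, and choose a $W$--curtain $k<v$ in $F$. By Step~3, some $g=\gamma^n$ with $n\in\NN$ satisfies $gv<k$. Then $gk<k$, so $|k,g^ik|\ge i$ for all $i\in\NN$, by Lemma~\ref{lem:sandwich}. On the other hand, $g^i$ fixes $V$ and $W$, so $|k,g^ik|\le2\dist_W(o(k),\rho^V_W)+E$ by (H1). This is a contradiction for large $i\in\NN$.
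\end{proof}

\subsection{Counting commutators}

\begin{prop}\label{prop:finite}
The group $\Delta$ has only finitely many commutators.
\end{prop}

\begin{proof}
Let $T$ be a finite set of commutators. We bound $|T|$. Note that if $w$ skewers $u$, then $w^{-1}$ skewers $u^*$, and $\gap(w^{-1}u^*,u^*)=\gap(wu,u)$. So by Proposition~\ref{prop:ends}, to bound the gaps of all elements of a symmetric subset of $\Delta$, it suffices to consider curtains in $F_1,\dots,F_e$.

In Case~1, let $Q=T\cup T^{-1}\cup\{1\}$. By Proposition~\ref{prop:case1}, no element of $\langle Q\rangle$ skewers any halfspace. Applying Proposition~\ref{prop:bochi} to $Q^k$ gives $k\ell(Q)<16(d+2)$ for every $k\in\mathbb N$. By Lemma~\ref{lem:cubecenter}, $Q$ stabilizes a cube. Hence $|T|\le2^dB$.

In Case~2, take the common refinement of the partitions of $T$ that Proposition~\ref{prop:case2} gives for $F_1,\dots,F_e$. It has at most $P_0^e$ classes. Let $T'$ be one of them, and let $Q=T'^{-1}T'$, a symmetric set. If $w\in Q^j$ skewers a curtain $u$, then $\gap(wu,u)\le Cj$. Proposition~\ref{prop:bochi} therefore gives
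\[
\ell(Q)\le\max\{16(d+2),4C\}.
\]
By Lemma~\ref{lem:hhgcurtains}, $Q$ is conjugate in $\mathbf G$ into a ball about the identity whose radius is a constant independent of $T$. This ball has the same finite cardinality as the corresponding ball in $G$. Since $|T'|\le|Q|$, this bounds $|T'|$, and hence $|T|$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:hhg} and~\ref{thm:cube}]
By Proposition~\ref{prop:finite}, and since $\Delta$ has finite index in $\Gamma$, there is $q\in\mathbb N$ such that every element of $\Delta$ has at most $q$ conjugates in $\Gamma$.

Let $H_n=\langle S_n\rangle$, and let $Z_n\le H_n$ be the subgroup of elements with finite conjugacy class in $H_n$. Each $\delta=(\delta_n)\in\Delta$ lies in a set of at most $q$ elements that is invariant under conjugation by $\mathbf S$. By {\L}o\'s's theorem, $\delta_n\in Z_n$ for almost every $n$. So $\Delta$ is contained in the ultraproduct $\mathbf Z$ of the $Z_n$.

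Let $g_1,\dots,g_m$ be left coset representatives for $\Delta$ in $\Gamma$. Then $\mathbf Sg_i\subseteq\bigcup_jg_j\mathbf Z$ for each $i$. By {\L}o\'s's theorem again, for almost every $n$ the set $S_n$ preserves a nonempty finite set of left cosets of $Z_n$ in $H_n$. For such $n$, the subgroup $Z_n$ has finite index in $H_n$ and so is finitely generated. Each of its generators has a centralizer of finite index, so the center of $Z_n$ has finite index in $H_n$. Thus $H_n$ is virtually abelian, contradicting the choice of $S_n$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Let $a,b\in S^M$ freely generate a free group. Then $|S^{Mn}|\ge3^n$, which gives the first bound. Every finite set of vertices in a $4$--regular forest has at least twice as many outside neighbors as elements. So some $g\in\{a^{\pm1},b^{\pm1}\}$ satisfies $|gZ\smallsetminus Z|\ge|Z|/2$. Finally, $|gZ\smallsetminus Z|\le M\max_{s\in S}|sZ\smallsetminus Z|$.
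\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ueg}]
A CAT(0) cube complex with a proper cocompact action is finite-dimensional, and the vertex stabilizers have bounded order. So Corollary~\ref{cor:growth} applies to the given subgroup $G$ in both cases. If $G$ has index $m$ and $S$ generates the ambient group, then $G$ is generated by $S'=G\cap S^{2m-1}$ \cite[Lemma~3.4]{ShW}. Hence $\lambda(S)\ge\lambda(S')/(2m-1)$.
\end{proof}

\begin{thebibliography}{AHPZ}

\bibitem[AHPZ]{AHPZ} C.~Abbott, M.~Hagen, H.~Petyt, and A.~Zalloum, \emph{Uniform undistortion from barycentres, and applications to hierarchically hyperbolic groups}, Anal. Geom. Metr. Spaces (2025), arXiv:2305.09742.

\bibitem[ANS]{ANS} C.~Abbott, T.~Ng, and D.~Spriano, \emph{Hierarchically hyperbolic groups and uniform exponential growth}, with an appendix by R.~Gupta and H.~Petyt, Math. Z. 306 (2024), arXiv:1909.00439.

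\bibitem[BHS]{BHS} J.~Behrstock, M.~Hagen, and A.~Sisto, \emph{Hierarchically hyperbolic spaces II: Combination theorems and the distance formula}, Pacific J. Math. 299 (2019).

\bibitem[Bow]{Bow} B.~Bowditch, \emph{Median and injective metric spaces}, Math. Proc. Cambridge Philos. Soc. 168 (2020).

\bibitem[Bre]{Bre} E.~Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.

\bibitem[BF]{BF} E.~Breuillard and K.~Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier 71 (2021).

\bibitem[CS]{CS} P.-E.~Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).

\bibitem[CFI]{CFI} I.~Chatterji, T.~Fern\'os, and A.~Iozzi, \emph{The median class and superrigidity of actions on CAT(0) cube complexes}, with an appendix by P.-E.~Caprace, J. Topol. 9 (2016).

\bibitem[Dur]{Dur} M.~Durham, \emph{Cubulating infinity in hierarchically hyperbolic spaces}, arXiv:2308.13689.

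\bibitem[DHS]{DHS} M.~Durham, M.~Hagen, and A.~Sisto, \emph{Boundaries and automorphisms of hierarchically hyperbolic spaces}, Geom. Topol. 21 (2017); correction, Geom. Topol. 24 (2020).

\bibitem[Fio]{Fio} E.~Fioravanti, \emph{The Tits alternative for finite rank median spaces}, Enseign. Math. 64 (2018).

\bibitem[GJN]{GJN} R.~Gupta, K.~Jankiewicz, and T.~Ng, \emph{Groups acting on CAT(0) cube complexes with uniform exponential growth}, Algebr. Geom. Topol. 23 (2023).

\bibitem[HHP]{HHP} T.~Haettel, N.~Hoda, and H.~Petyt, \emph{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. 27 (2023).

\bibitem[Hag]{Hag} M.~Hagen, \emph{Non-colorable hierarchically hyperbolic groups}, Internat. J. Algebra Comput. 33 (2023).

\bibitem[Hug]{Hug} S.~Hughes, \emph{Lattices in a product of trees, hierarchically hyperbolic groups and virtual torsion-freeness}, Bull. Lond. Math. Soc. 54 (2022).

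\bibitem[KS]{KS} A.~Kar and M.~Sageev, \emph{Uniform exponential growth for CAT(0) square complexes}, Algebr. Geom. Topol. 19 (2019).

\bibitem[Lan]{Lang} U.~Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. 5 (2013).

\bibitem[Man]{Man} J.~Mangahas, \emph{Uniform uniform exponential growth of subgroups of the mapping class group}, Geom. Funct. Anal. 19 (2010).

\bibitem[Ore]{Ore} E.~Oreg\'on-Reyes, \emph{Properties of sets of isometries of Gromov hyperbolic spaces}, Groups Geom. Dyn. 12 (2018).

\bibitem[PSZ]{PSZ} H.~Petyt, D.~Spriano, and A.~Zalloum, \emph{Hyperbolic models for CAT(0) spaces}, Adv. Math. 450 (2024).

\bibitem[SW]{SW} M.~Sageev and D.~Wise, \emph{The Tits alternative for CAT(0) cubical complexes}, Bull. London Math. Soc. 37 (2005).

\bibitem[SS1]{SS1} R.~Sauer and E.~Schesler, \emph{Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

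\bibitem[SS2]{SS2} R.~Sauer and E.~Schesler, \emph{An acylindrically hyperbolic group of non-uniform exponential growth}, arXiv:2606.15945.

\bibitem[ShW]{ShW} P.~Shalen and P.~Wagreich, \emph{Growth rates, $\mathbb Z_p$-homology, and volumes of hyperbolic $3$-manifolds}, Trans. Amer. Math. Soc. 331 (1992).

\bibitem[She]{She} S.~Shepherd, \emph{A cubulation with no factor system}, arXiv:2208.10421.

\bibitem[WY]{WY} R.~Wan and W.~Yang, \emph{Uniform exponential growth for groups with proper product actions on hyperbolic spaces}, arXiv:2307.08400.

\bibitem[Wil]{Wil} J.~Wilson, \emph{On exponential growth and uniformly exponential growth for groups}, Invent. Math. 155 (2004).

\bibitem[Zal]{Zal} A.~Zalloum, \emph{Effective flipping, skewering and rank rigidity for cubulated groups with factor systems}, arXiv:2305.16298.

\end{thebibliography}

\end{document}
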